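\documentclass[conference,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\E}{\mathbf{E}}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\Poi}{\mathrm{Poi}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\per}{per}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\begin{document}

\title{The Price of Universal Plug-in Estimation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to logarithmic factors, how many samples a single estimate of a discrete distribution needs in order to replace every estimator tailored to a symmetric quantity. We construct a distribution estimator that uses $O(n^{7/6}\log^4 n)$ samples, and whose plug-in estimate solves, with at most twice the error, any symmetric problem that can be solved with $n$ samples. No distribution estimator has a smaller exponent, even for additive problems. Previously, the overhead was only known to lie between logarithmic and about $\sqrt n$. We also show that profile maximum likelihood needs exponent at least $6/5$, and is therefore polynomially suboptimal. If all problems must be solved at once, the optimal exponent is $4/3$. On rare-events sources the overhead is at most polylogarithmic. The main tool is a bound on the Hellinger distance between unlabeled samples in terms of power sums, which we derive from a zero-free region of the permanent.
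\end{abstract}

\section{Introduction}

We study the cost of answering all label-invariant questions about a source by estimating the source once and plugging in. For $2\le k\le\infty$, let $\cP_k$ be the set of finitely supported distributions on an alphabet of $k$ symbols. The questions are those of the following definition.

\begin{definition}\label{def:solvable}
The \emph{profile} of a sample is the multiset of the counts of the symbols that appear in it. Let $\Pi_n(p)$ be the law of the profile of $n$ independent draws from $p$. A \emph{symmetric problem} is a pair $(F,\varepsilon)$, where $\varepsilon>0$ and $F$ is a map from $\cP_k$ to a metric space that is invariant under relabeling. The problem is \emph{$n$-solvable} if some (possibly randomized) function $\hat F$ of the profile of $n$ draws satisfies
\[
\Pb_p\big(\mathrm{dist}(\hat F,F(p))>\varepsilon\big)\le 1/10\qquad\text{for all }p\in\cP_k .
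\]
\end{definition}

For finite $k$ the restriction to profiles loses nothing, since one can randomly permute the labels and the order of the sample before applying any estimator.

Wagner, Viswanath and Kulkarni \cite{wvk} solved several symmetric problems for \emph{rare-events sources}, whose probabilities are all of order $1/n$, with a separate estimator for each. Ohannessian, Tan and Dahleh \cite{otd}, OTD hereafter, asked for a universal method. They showed that a single fitted mixing distribution is consistent for a large class of `canonical' problems in that regime. The same goal has since been pursued on general alphabets and with finite-sample guarantees, through linear programming \cite{vv}, local moment matching \cite{hjw}, and the profile maximum likelihood (PML) distribution of \cite{osvz}. These estimators are sample-optimal for many particular problems in suitable ranges of accuracy \cite{ados,ho,hs}.

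For the class of all symmetric problems, the known bounds are far apart. Acharya, Das, Orlitsky and Suresh \cite{ados} showed that, on $m$ samples, PML matches any estimator with twice the error and $e^{3\sqrt m}$ times the failure probability. By the median trick, PML therefore handles every real-valued $n$-solvable problem with $m=O(n^2)$. The refinement of Han and Shiragur \cite{hs} corresponds to $m=n^{3/2+o(1)}$, with a slightly larger error. In the other direction, Han \cite{han} showed that plug-in estimators lose a logarithmic factor on Lipschitz problems at high accuracy. His bound needs an assumption on the estimator, which he conjectured to be unnecessary. We close the polynomial gap. Up to logarithmic factors:
\begin{itemize}
\item $n^{7/6}$ samples are necessary and sufficient for one distribution estimator to handle each $n$-solvable problem.
\item $n^{4/3}$ samples are necessary and sufficient to handle all of them on the same event.
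\item PML needs at least $n^{6/5}$ samples for the first task.
\end{itemize}

The ideas and the organization of the paper are as follows. Section \ref{sec:problems} states these results. In Section \ref{sec:method} we reduce universality to finding $\hat p$ such that a fresh profile drawn from $\hat p$ looks like one drawn from $p$, \emph{after averaging over $\hat p$}. Averaging can save a square root of the dimension, as it does in sample amplification \cite{agsv}.

Two facts let us realize this saving. In Section \ref{sec:unlabeled} we show that the law of an unlabeled sample is Lipschitz, in Hellinger distance, in the power sums of its parameters. Han and Niles-Weed \cite{hnw} compared such laws with their i.i.d.\ approximations. We need a comparison between two of them that vanishes as they approach each other, and we obtain it from a theorem of Barvinok \cite{barvinok}. In Section \ref{sec:construction} we show that a minimum distance fit of power sums is unbiased to second order, even at the boundary of the moment space. The resulting estimator is a variant of the local moment matching of Han, Jiao and Weissman \cite{hjw}. It differs in fitting exactly one atom per symbol in each heavy group, and in forming groups at the resolution of $n$ samples rather than $m$.

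Section \ref{sec:lower} proves the lower bounds. Its sources have about $n^{1/3}$ well-separated probabilities, a geometry familiar from profile redundancy \cite{ado}, from \cite{han}, and from the $n^{7/6}$ lower bound for competitive closeness testing \cite{adjops}. In Section \ref{sec:applications} we return to rare-events sources and prove Han's conjecture.

\subsubsection*{Notation}
Logarithms are natural, $C$ denotes absolute constants, and $n$ is sufficiently large. We write $H^2(P,Q)=\sum_x(\sqrt{P(x)}-\sqrt{Q(x)})^2$. Recall that $H$ is a metric, that $H^2$ is jointly convex and subadditive over products, and that $\TV^2\le H^2\le\chi^2$ and $4\TV^2\le\chi^2$. For $y\in\mathbb C^K$ we put $S_j(y)=\sum_a y_a^j$, and $|y|$ is the Euclidean norm. If $\E e^{tY}\le\exp(\mu(e^t-1))$ for all real $t$, as for a Poisson or binomial variable of mean $\mu$, then Chernoff's bound gives
\begin{equation}\label{eq:tail}
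\Pb(|Y-\mu|\ge u)\le 2\exp\Big(-\frac{u^2}{2(\mu+u)}\Big).
\end{equation}

\section{Universality over Symmetric Problems}\label{sec:problems}

\subsection{Definitions and Examples}

\begin{definition}\label{def:universal}
Let $\hat p$ be a (possibly randomized) estimator with values in $\cP_k$, based on $m$ independent draws from $p$. Consider the inequality
\begin{equation}\label{eq:goal}
\mathrm{dist}(F(\hat p),F(p))\le 2\varepsilon .
\end{equation}
\begin{itemize}
\item[(i)] We call $\hat p$ \emph{$n$-universal} if, for every $p\in\cP_k$ and every $n$-solvable $(F,\varepsilon)$, inequality \eqref{eq:goal} holds with probability at least $2/3$.
\item[(ii)] We call $\hat p$ \emph{simultaneously $n$-universal} if, for every $p\in\cP_k$, with probability at least $2/3$ inequality \eqref{eq:goal} holds for all $n$-solvable $(F,\varepsilon)$.
\end{itemize}
Let $m_{\rm u}(n,k)$ and $m_{\rm s}(n,k)$ be the least $m\ge n$ for which an estimator of type (i), respectively (ii), exists.
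\end{definition}

We call $F$ \emph{additive} if $F(p)=\sum_a f(p(a))$ for a continuous $f$ with $f(0)=0$. Such quantities are integrals against the law of $np(X)$, $X\sim p$, which is the form of the canonical problems of OTD. Entropy and power sums are examples. Definition \ref{def:solvable} also covers the sorted distribution in any metric, and quantities with no continuity at all. Under (ii), the problem may even be chosen after seeing $\hat p$.

\subsection{Main Results}

\begin{theorem}\label{thm:main}
For all sufficiently large $n$ and all $2\le k\le\infty$, with $d_*=\min\{k,n^{1/3}\}$,
\[
\frac{n\sqrt{d_*}}{C\log^2 n}\le m_{\rm u}(n,k)\le Cn\sqrt{d_*}\,\log^4 n,
\qquad
\frac{n\,d_*}{C\log^2 n}\le m_{\rm s}(n,k)\le Cn\,d_*\log^4 n .
\]
The lower bounds hold even if \eqref{eq:goal} is required only for additive $F$.
\end{theorem}

A PML estimator maximizes, over $\cP_k$, the probability of the observed profile.

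\begin{theorem}\label{thm:pml}
Let $n^{2/5}\le k<\infty$ and $n\le m\le n^{6/5}/\log^2 n$. There are an additive $n$-solvable problem and a source $p\in\cP_k$ for which every PML estimator based on $m$ samples violates \eqref{eq:goal} with probability $1-o(1)$.
\end{theorem}

The proofs of all the lower bounds apply equally when the factor $2$ in \eqref{eq:goal} is replaced by any other constant.

\section{Solution Methodology}\label{sec:method}

We first remove the problem $(F,\varepsilon)$ from the picture.

\begin{lemma}\label{lem:reduction}
\emph{(i)} If $\TV(\E\,\Pi_n(\hat p),\Pi_n(p))\le1/10$ for all $p\in\cP_k$, then $\hat p$ is $n$-universal.

\emph{(ii)} If $p,q\in\cP_k$ and $\TV(\Pi_n(q),\Pi_n(p))<4/5$, then $\mathrm{dist}(F(q),F(p))\le2\varepsilon$ for every $n$-solvable $(F,\varepsilon)$. In particular, if $\E\,\TV(\Pi_n(\hat p),\Pi_n(p))\le1/10$ for all $p\in\cP_k$, then $\hat p$ is simultaneously $n$-universal.
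\end{lemma}
\begin{IEEEproof}
(i) Draw a fresh profile from $\Pi_n(\hat p)$ and apply $\hat F$ to it. Conditioning on $\hat p$ shows that the result is within $\varepsilon$ of $F(\hat p)$, except with probability $1/10$. The unconditional law of this profile is $\E\,\Pi_n(\hat p)$, so the result is also within $\varepsilon$ of $F(p)$, except with probability $2/10$. Thus \eqref{eq:goal} fails with probability at most $3/10$.

(ii) Under $p$, the estimate $\hat F$ is within $\varepsilon$ of $F(p)$ with probability at least $9/10$, and within $\varepsilon$ of $F(q)$ with probability greater than $9/10-4/5$. These events intersect. The last claim follows from Markov's inequality.
\end{IEEEproof}

The dimension that governs these two conditions is
\[
D_n(p)=\#\big\{\lfloor\sqrt{np(a)}\rfloor : p(a)>0\big\}.
\]
If $D_n(p)=D$, then $\sum_{j<D}j^2\le n$. Hence $D_n(p)\le\min\{k,1+(3n)^{1/3}\}$ on $\cP_k$. The upper bounds in Theorem \ref{thm:main} therefore follow from Lemma \ref{lem:reduction} and the next result.

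\begin{theorem}\label{thm:upper}
For every $\eta\in(0,1)$ there is $C_\eta$ such that, for all $n\ge C_\eta$, $m$ and $k$, there is an $m$-sample estimator $\hat p$ with values in $\cP_k$ that has the following properties for every $p\in\cP_k$.
\begin{itemize}
\item[(i)] If $m\ge C_\eta\, n\sqrt{D_n(p)}\log^4n$, then $\TV(\E\,\Pi_n(\hat p),\Pi_n(p))\le\eta$.
\item[(ii)] If $m\ge C_\eta\, nD_n(p)\log^4n$, then $\E\,\TV(\Pi_n(\hat p),\Pi_n(p))\le\eta$.
\end{itemize}
\end{theorem}

We will split the symbols into about $D_n(p)$ groups. Ignoring logarithms, each group contributes $n/m$ to the squared Hellinger distance, but only $(n/m)^2$ after averaging over $\hat p$. This accounts for the difference between (i) and (ii).

\section{Unlabeled Samples and Power Sums}\label{sec:unlabeled}

\subsection{A Hellinger Bound}

To compare two multisets of parameters, we join their power sums by a straight line. The multisets along this line are in general complex, so we need two facts about complex parameters. The first is from \cite{barvinok}.

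\begin{theorem*}[Barvinok]
A square complex matrix whose entries all lie within $0.19$ of $1$ has nonzero permanent.
\end{theorem*}

The second is due to Buckholtz \cite{buckholtz}, with a slightly better constant.

\begin{lemma}\label{lem:roots}
If $z\in\mathbb C^K$, $R>0$, and $|S_j(z)|\le KR^j$ for $j=1,\dots,K$, then $\max_a|z_a|<5R$.
\end{lemma}
\begin{IEEEproof}
Take $R=1$. The polynomial $\prod_a(1-z_au)$ is the degree-$K$ Taylor polynomial of $G(u)=\exp(-\sum_{j\le K}S_j(z)u^j/j)$. The $j$th coefficient of $G$ is at most that of $(1-u)^{-K}$ in modulus, hence at most $2^{K+j-1}$. For $|u|\le1/5$, the Taylor remainder is thus at most $\frac13(4/5)^K$, whereas $|G(u)|\ge(1-|u|)^K\ge(4/5)^K$. So the polynomial has no zero in $|u|\le1/5$.
\end{IEEEproof}

\begin{theorem}\label{thm:hellinger}
Let $\nu$ be a distribution on a finite set. For each $x$ in this set, let $f_z(x)$ be analytic in $|z|<40$ and real for real $z$, with
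\[
\sum_x f_z(x)\nu(x)=1,\qquad |f_z(x)-1|\le1/10 .
\]
For $y\in[-2,2]^K$, let $P_y$ be the law of the multiset of $K$ independent draws, one from each $f_{y_a}\nu$. Then, for $y,y'\in[-2,2]^K$,
\[
H^2(P_y,P_{y'})\le 8K\tau^2,\qquad\text{where }\ \tau=\max_{1\le j\le K}\frac{|S_j(y')-S_j(y)|}{K4^j}.
\]
\end{theorem}
\begin{IEEEproof}
If $\tau=0$ the two multisets coincide, and if $\tau>1/2$ the bound exceeds $2$. So let $0<\tau\le1/2$. For complex $t$, Newton's identities give a unique multiset $z(t)$ of $K$ complex numbers with
\[
S_j(z(t))=S_j(y)+t\,\big(S_j(y')-S_j(y)\big),\qquad j=1,\dots,K.
\]
For $|t|<1/\tau$ these sums are at most $K(2^j+4^j)\le K6^j$ in modulus, so $\max_a|z_a(t)|<30$ by Lemma \ref{lem:roots}. For $x=(x_1,\dots,x_K)$, define
\[
A_x(t)=\frac1{K!}\per\big(f_{z_a(t)}(x_b)\big)_{a,b\le K}.
\]
Then $A_x(0)$ and $A_x(1)$ are the densities, relative to $\nu^{\otimes K}$, of the two samples listed in uniformly random order. Expanding the permanent shows that $\sum_xA_x(t)\nu^{\otimes K}(x)=1$ for all $|t|<1/\tau$.

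The permanent is a symmetric analytic function of $(z_1,\dots,z_K)$. Its Taylor polynomials at $0$ converge uniformly for $\max_a|z_a|\le30$, and each is a real polynomial in $S_1,\dots,S_K$. Hence $A_x$ is analytic in $|t|<1/\tau$ and real for real $t$. By Barvinok's theorem it has no zeros. It is therefore positive for real $t$, and
\[
\varphi(t)=\log\frac{A_x(t)}{A_x(0)}=\sum_{i\ge1}\varphi_it^i
\]
is analytic in $|t|<1/\tau$, with real coefficients. Since $|A_x(t)|\le1.1^K$ and $A_x(0)\ge0.9^K$, we have $\mathrm{Re}\,\varphi\le K/4$. The Borel--Carath\'eodory inequality gives $|\varphi_i|\le K\tau^i/2$. The linear term cancels in $\varphi(1)-2\varphi(1/2)$, so this difference is at most $\sum_{i\ge2}|\varphi_i|\le K\tau^2$ in modulus. Thus
\[
\sqrt{A_x(0)A_x(1)}\ \ge\ A_x(1/2)\,e^{-K\tau^2/2}.
\]
Summing against $\nu^{\otimes K}$ gives $H^2(P_y,P_{y'})\le2(1-e^{-K\tau^2/2})\le K\tau^2$.
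\end{IEEEproof}

\subsection{Poisson Counts}

Fix $\gamma\in(0,1/12]$. Until the end of Section \ref{sec:construction}, $n$ is large in terms of $\gamma$, and
\[
L=\lceil10^6\gamma^{-1/2}\log n\rceil,\qquad S(y)=(S_j(y))_{j=1}^L,\qquad \|u\|^2=\sum_{j=1}^L16^{-j}u_j^2 .
\]

\begin{lemma}\label{lem:poisson}
Let $c\ge\gamma$, $w=\sqrt c/L$ and $K\le n^2$. For $y\in[-2,2]^K$, let $M_y$ be the law of the multiset of independent $\Poi(c+wy_a)$ counts. Then
\[
H^2(M_y,M_{y'})\le\frac{24}{K}\|S(y)-S(y')\|^2+n^{-2}.
\]
\end{lemma}
\begin{IEEEproof}
Let $\nu$ be $\Poi(c)$ conditioned on the window $|x-c|\le10^{-4}L\sqrt c$, and put
\[
f_z(x)=\frac{(1+wz/c)^{x-c}}{\sum_{x'}\nu(x')(1+wz/c)^{x'-c}} .
\]
For $|z|<40$ we have $|wz/c|\le1/2$, and on the window $|(x-c)\log(1+wz/c)|\le0.008$. So Theorem \ref{thm:hellinger} applies. For $z\in[-2,2]$, the law $f_z\nu$ is $\Poi(c+wz)$ conditioned on the window, whose complement has probability at most $n^{-10}$ by \eqref{eq:tail}. Hence $H^2(M_y,P_y)\le2Kn^{-10}$, and likewise for $y'$. The terms with $j>L$ in the definition of $\tau$ are at most $2^{1-L}$, so $K\tau^2\le\|S(y)-S(y')\|^2/K+K4^{1-L}$. The triangle inequality completes the proof.
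\end{IEEEproof}

Small rates are handled by multivariate Poisson approximation \cite{roos}. We include a proof by the Charlier--Parseval method \cite{zh}.

\begin{lemma}\label{lem:light}
Consider finitely many independent counts $\Poi(\lambda_a)$ with $\lambda_a\le2\gamma$. For $j\ge1$, let $\Phi_j$ be the number of counts equal to $j$, and let $\mu_j=\E\Phi_j$. The law of $(\Phi_j)_{j\ge1}$ is within $\sqrt\gamma$ of $\bigotimes_j\Poi(\mu_j)$ in total variation.
\end{lemma}
\begin{IEEEproof}
It suffices to treat finitely many $j$, all with $\mu_j>0$. Put $q_{aj}=e^{-\lambda_a}\lambda_a^j/j!$ and $\ell_a(u)=\sum_jq_{aj}u_j$. Then
\[
G(u):=\E\prod_j(1+u_j)^{\Phi_j}e^{-\mu_ju_j}=\prod_a(1+\ell_a(u))e^{-\ell_a(u)} .
\]
The function $(1+u)^xe^{-\mu u}$ generates the Charlier polynomials, which are orthogonal under $\Poi(\mu)$ with squared norms $i!\mu^i$. Write $G(u)=\sum_\alpha g_\alpha u^\alpha$ in multi-index notation. Parseval's identity gives
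\[
1+\chi^2=\sum_\alpha g_\alpha^2\,\alpha!/\mu^\alpha=\E|G(Z)|^2,
\]
where the $Z_j$ are independent circular complex Gaussians with $\E|Z_j|^2=1/\mu_j$. Since $|(1+\ell)e^{-\ell}|^2\le e^{|\ell|^2}$, the right side is at most $\E\exp(\sum_a|\ell_a(Z)|^2)=\det(I-A)^{-1}$. Here $A$ is positive semidefinite, with
\[
\mathrm{tr}\,A=\sum_{j}\sum_aq_{aj}^2/\mu_j\le\sum_{j\ge1}\max_aq_{aj}\le e^{2\gamma}-1\le3\gamma .
\]
Thus $1+\chi^2\le1/(1-3\gamma)$, and $\chi^2\le4\gamma$.
\end{IEEEproof}

\section{Constructing $\hat p$ via Local Minimum Distance Estimation}\label{sec:construction}

We now prove Theorem \ref{thm:upper}. Put $\gamma=(\eta/5)^2$, $r=\lfloor m/(8n)\rfloor$, $D=D_n(p)$ and $\lambda_a=2np(a)$. With $C_\eta$ large, we have $r\ge2L^4\sqrt D$ in case (i) and $r\ge2L^4D$ in case (ii). When $r<2L^4$ nothing is claimed and the estimator is arbitrary.

A \emph{batch} is a sample of $\Poi(2n)$ draws, so that its counts are independent $\Poi(\lambda_a)$. We use $2r$ independent batches. They require more than $m$ draws with probability $o(1)$. In that event the output is arbitrary, which changes both bounds by $o(1)$, so we analyze the estimator as if the batches were always available. Let $U_a$ and $V_a$ be the total counts of $a$ in the first $r$ and the last $r$ batches. These are independent $\Poi(r\lambda_a)$ variables.

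\subsection{Grouping the Symbols}

Define $c_1=\gamma$, $w_b=\sqrt{c_b}/L$ and $c_{b+1}=c_b+w_b/2$. A symbol is \emph{light} if $U_a/r<\gamma$. It belongs to \emph{heavy group} $b$ if $c_b\le U_a/r<c_{b+1}$.

\begin{lemma}\label{lem:groups}
With probability $1-o(1)$, uniformly in $p$, the following hold. Every light symbol has $\lambda_a\le2\gamma$. Every symbol in heavy group $b$ has $|\lambda_a-c_b|\le w_b$. There are at most $CLD$ nonempty heavy groups, each with at most $n^2$ symbols.
\end{lemma}
\begin{IEEEproof}
If $\lambda_a<\gamma/2$, then
\[
\Pb(U_a\ge r\gamma)\le\E[U_a;U_a\ge r\gamma]=r\lambda_a\Pb(U_a\ge r\gamma-1)\le2r\lambda_ae^{-r\gamma/C}.
\]
These bounds sum to $o(1)$, so we may assume that all such symbols are light. There are at most $4n/\gamma\le n^2$ other symbols. By \eqref{eq:tail}, each satisfies $|U_a/r-\lambda_a|\le\sqrt{\lambda_a}/(4L)$ except with probability $2e^{-r/(64L^2)}$, and we may assume that they all do. Then $\lambda_a\le2U_a/r$, which proves the first claim. In heavy group $b$ it gives $\lambda_a\le4c_b$, hence $|U_a/r-\lambda_a|\le w_b/2$, which proves the second.

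Finally, if group $b$ is nonempty, then $\sqrt{c_b}$ is within $1/L$ of some $\sqrt{\lambda_a}$. The numbers $\sqrt{\lambda_a}$ lie in $D$ intervals of length $\sqrt2$, and $\sqrt{c_{b+1}}-\sqrt{c_b}\ge1/(6L)$.
\end{IEEEproof}

From now on we condition on a value of $(U_a)$ for which these conclusions hold.

\subsection{The Heavy Groups}

Fix a heavy group with $K\ge1$ symbols, and drop the index $b$. Its unknown parameters are $z_a=(\lambda_a-c)/w\in[-1,1]$. Define polynomials $h_j$ by
\[
\sum_{j\ge0}h_j(V)\frac{u^j}{j!}=e^{-uc/w}\Big(1+\frac u{rw}\Big)^V,
\]
and put $\hat S_j=\sum_ah_j(V_a)$ for $1\le j\le L$, the sum being over the group. Choose
\[
\hat z\in\mathop{\rm argmin}_{y\in[-2,2]^K}\|S(y)-\hat S\| .
\]
The fitted rates of the group are the $K$ positive numbers $c+w\hat z_a$.

The next lemma is the source of the exponent $7/6$. The first-order noise in $\hat S$ can be reproduced by a mean-zero displacement of $z$ in a subspace of dimension at most $L$. So $\hat S$ is feasible up to second-order terms, and the fit has to correct only those.

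\begin{lemma}\label{lem:heavy}
Let $s^2=2L^2/r$, and let $M_y$ be as in Lemma \ref{lem:poisson}. Then
\[
H^2(\E M_{\hat z},M_z)\le CL^2s^4+2n^{-2},\qquad
\E H^2(M_{\hat z},M_z)\le Cs^2+n^{-2}.
\]
\end{lemma}
\begin{IEEEproof}
By the choice of $\hat z$, every $y\in[-2,2]^K$ satisfies $\|S(\hat z)-S(y)\|\le2\|\hat S-S(y)\|$. Lemma \ref{lem:poisson} then gives
\begin{equation}\label{eq:oracle}
H^2(M_{\hat z},M_y)\le\frac{96}K\|\hat S-S(y)\|^2+n^{-2}.
\end{equation}
We \emph{(a)} expand $\hat S$, \emph{(b)} apply \eqref{eq:oracle} to a random displacement of $z$, and \emph{(c)} show that this displacement is hard to detect after averaging.

\emph{Part (a) --} Define random variables $Q_{a,i}$ by
\[
\sum_{i\ge0}Q_{a,i}\frac{u^i}{i!}=e^{-u\lambda_a/w}\Big(1+\frac u{rw}\Big)^{V_a}.
\]
The product of this series at $u$ and at $u'$ has expectation $\exp(uu's_a^2)$, where $s_a^2=\lambda_a/(rw^2)\le s^2$. So the $Q_{a,i}$ are orthogonal, with $Q_{a,0}=1$ and $\E Q_{a,i}^2=i!s_a^{2i}$. Put $e_a=Q_{a,1}=(V_a/r-\lambda_a)/w$. Multiplying the series by $e^{uz_a}$ gives $h_j(V_a)=\sum_i\binom jiz_a^{j-i}Q_{a,i}$. Hence, for $j\le L$,
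\begin{equation}\label{eq:expand}
\hat S_j=S_j(z)+j\sum_az_a^{j-1}e_a+R_j,\qquad
\E R_j^2\le K\sum_{i\ge2}\frac{(js)^{2i}}{i!}\le K(js)^4,
\end{equation}
where we used $Ls\le1$. In particular $\E\|\hat S-S(z)\|^2\le CKs^2$, and \eqref{eq:oracle} with $y=z$ proves the second claim.

\emph{Part (b) --} Let $v$ be the orthogonal projection of $e=(e_a)$ on the span of the vectors $(z_a^{j-1})_a$, $j=1,\dots,L$. This subspace is not random, so $\E v=0$. The $e_a$ are independent and centered, with $\E e_a^2\le s^2$ and, since $r\lambda_a\ge1$, with $\E e_a^4\le4s^4$. Thus $\E\langle u,e\rangle^2\le s^2$ and $\E\langle u,e\rangle^4\le4s^4$ for every unit vector $u$. Using an orthonormal basis of the subspace, we obtain
\[
\E|v|^2\le Ls^2,\qquad \E|v|^4\le4L^2s^4 .
\]
Let $\tilde v=v\one\{|v|\le1\}$. Then $z+\tilde v\in[-2,2]^K$ and $|v-\tilde v|\le|v|^2$. We may replace $e$ by $v$ in \eqref{eq:expand}. Taylor's formula for $S_j(z+\tilde v)$ then yields
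\[
|\hat S_j-S_j(z+\tilde v)|\le|R_j|+j\sqrt K\,|v|^2+j^22^j|v|^2 .
\]
Therefore $\E\|\hat S-S(z+\tilde v)\|^2\le CKL^2s^4$. By joint convexity and \eqref{eq:oracle},
\begin{equation}\label{eq:partb}
H^2(\E M_{\hat z},\E M_{z+\tilde v})\le\E H^2(M_{\hat z},M_{z+\tilde v})\le CL^2s^4+n^{-2}.
\end{equation}

\emph{Part (c) --} Revealing the labels of the counts can only increase $\chi^2$. With $\tilde v'$ an independent copy of $\tilde v$, the second moment of the labeled Poisson likelihood ratio gives
\[
1+\chi^2(\E M_{z+\tilde v}\,\|\,M_z)\le\E e^\theta,\qquad
\theta=\sum_a\frac{w^2}{\lambda_a}\tilde v_a\tilde v'_a .
\]
As $w^2\le\lambda_a$, we have $|\theta|\le|\tilde v||\tilde v'|\le1$, so $e^\theta\le1+\theta+\theta^2$. Moreover,
\[
\E\theta\le|\E\tilde v|^2=|\E(v-\tilde v)|^2\le(\E|v|^2)^2,\qquad \E\theta^2\le(\E|v|^2)^2.
\]
Hence $H^2(\E M_{z+\tilde v},M_z)\le2L^2s^4$. Together with \eqref{eq:partb}, this proves the first claim.
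\end{IEEEproof}

\subsection{The Light Group}

For a finite multiset $\Lambda$ of rates, let $\mu_j(\Lambda)=\sum_{\lambda\in\Lambda}e^{-\lambda}\lambda^j/j!$ for $j\ge1$, and let $M(\Lambda)$ be the law of the profile of independent Poisson counts with these rates. Put $\delta^2(\mu,\mu')=\sum_{j\ge1}(\sqrt{\mu_j}-\sqrt{\mu'_j})^2$.

Let $\hat\mu_j$ be the number of light symbols that appear exactly $j$ times in a batch, averaged over the last $r$ batches. Consider the finite multisets in $[0,2\gamma]$ whose size is at most $k$ minus the number of heavy symbols. Among them, choose $\hat\Lambda_0$ to minimize $\delta^2(\mu(\hat\Lambda_0),\hat\mu)$ to within $1/n$. This step is a relative of the minimum distance fit of OTD.

The multiset $\Lambda_0$ of true positive light rates is one of the candidates. Write $\mu=\mu(\Lambda_0)$. Each $\hat\mu_j$ has mean $\mu_j$ and variance at most $\mu_j/r$, and $\sum_{j>L}\mu_j\le2n(2\gamma)^L\le1/n$. So
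\[
\E\,\delta^2(\hat\mu,\mu)\le\sum_{j\ge1}\min\{1/r,2\mu_j\}\le L/r+2/n=o(1),
\]
and consequently $\E\,\delta^2(\mu(\hat\Lambda_0),\mu)=o(1)$. The Hellinger distance between two products of Poisson laws is at most the $\delta$-distance between their means. Applying Lemma \ref{lem:light} twice, we get
\begin{equation}\label{eq:lightbound}
\E\,\TV(M(\hat\Lambda_0),M(\Lambda_0))\le2\sqrt\gamma+o(1).
\end{equation}

\subsection{Combining the Groups}

Let $\hat\Lambda$ be the multiset of all fitted rates. The estimator $\hat p$ is $\hat\Lambda$ normalized to total mass one, with arbitrary labels (and is arbitrary if the total is zero). By construction $\hat p\in\cP_k$.

\begin{IEEEproof}[Proof of Theorem \ref{thm:upper}]
Let $\Lambda=\{\lambda_a\}$. The fits of different groups use the counts of disjoint sets of symbols, so they are independent given $(U_a)$. The averaged joint law of the groups' profiles is therefore the product of their averaged laws. The overall profile is a function of the groups' profiles. Lemmas \ref{lem:groups} and \ref{lem:heavy} and inequality \eqref{eq:lightbound} thus give
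\begin{align*}
\TV(\E M(\hat\Lambda),M(\Lambda))&\le2\sqrt\gamma+\sqrt{CDL^7/r^2}+o(1),\\
\E\,\TV(M(\hat\Lambda),M(\Lambda))&\le2\sqrt\gamma+\sqrt{CDL^3/r}+o(1).
\end{align*}
The middle terms are $O(L^{-1/2})$ in cases (i) and (ii) respectively. By convexity and Lemma \ref{lem:groups}, both bounds survive averaging over $(U_a)$.

It remains to pass to exactly $n$ draws. Given a Poisson profile with at least $n$ draws, keep $n$ of them uniformly at random, and otherwise report failure. This maps $M(\Lambda)$ to a mixture of $\Pi_n(p)$ and failure, and $M(\hat\Lambda)$ to a mixture of $\Pi_n(\hat p)$ and failure. Failure has probability $o(1)$ under $M(\Lambda)$, and hence at most $2\sqrt\gamma+o(1)$ under $\E M(\hat\Lambda)$. In either case, the distance in the theorem is at most $4\sqrt\gamma+o(1)\le\eta$.
\end{IEEEproof}

\section{Lower Bounds}\label{sec:lower}

\subsection{A Family of Additive Problems}

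In this section $N=n/3$, and the rate of a symbol is $\lambda_a=Np(a)$. Let $d$ and $K$ be positive integers with
\begin{equation}\label{eq:size}
d^2K\le\frac n{10^6\log n}.
\end{equation}
Put $\bar\lambda=N/K$ and $\Delta=100\sqrt{\bar\lambda\log n}$. For $i=1,\dots,d$, let
\[
c_i=\bar\lambda+(2i-d-1)\Delta,\qquad I_i=[c_i-\Delta,c_i+\Delta).
\]
These intervals are disjoint, and they lie in $[\bar\lambda/2,3\bar\lambda/2]$ by \eqref{eq:size}. For $Y\sim\Poi(\lambda)$, let $\alpha_i(\lambda)=\Pb(Y\in I_i)$ and $t_i(\lambda)=\E[Y\mid Y\in I_i]$, with $t_i(0)=c_i$. For $\xi\in\prod_iI_i$ and $\sigma\in\{\pm1\}^d$, define the additive quantities
\begin{align*}
F_0(p)&=\sum_{a,i}\alpha_i(\lambda_a)^2, &
F_\xi(p)&=\sum_{a,i}\alpha_i(\lambda_a)^2\,\frac{(t_i(\lambda_a)-\xi_i)^2}{\Delta^2},\\
T_i(p)&=\sum_a\alpha_i(\lambda_a)\frac{t_i(\lambda_a)-c_i}\Delta, &
G_\sigma(p)&=\sum_i\sigma_iT_i(p).
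\end{align*}
Call $p$ \emph{aligned} if it has $K$ atoms and each has its rate within $\Delta/2$ of some center $c_{i(a)}$.

\begin{lemma}\label{lem:family}
Each of $F_0$, $F_\xi$ and $G_\sigma$ is $n$-solvable with $\varepsilon=25\sqrt K$, for every $k$. For aligned $p$, up to errors $O(n^{-2})$,
\[
F_0(p)=K,\qquad F_\xi(p)=\sum_a\frac{(\lambda_a-\xi_{i(a)})^2}{\Delta^2},\qquad
T_i(p)=\sum_{a:\,i(a)=i}\frac{\lambda_a-c_i}\Delta,
\]
where the sums run over the atoms of $p$.
\end{lemma}
\begin{IEEEproof}
Except with probability $o(1)$, a sample of size $n$ supplies independent counts $Y_a,Y_a'\sim\Poi(\lambda_a)$. The three quantities have the unbiased estimators $\sum_ag(Y_a,Y'_a)$, where $g(Y,Y')$ is respectively
\[
\sum_i\one\{Y,Y'\in I_i\},\qquad
\sum_i\one\{Y,Y'\in I_i\}\frac{(Y-\xi_i)(Y'-\xi_i)}{\Delta^2},\qquad
\sum_i\sigma_i\one\{Y\in I_i\}\frac{Y-c_i}\Delta .
\]
These can be simulated from the profile. In each case $|g|\le4\cdot\one\{Y\ge\bar\lambda/2\}$. For every source, Markov's inequality bounds the variance by $16\sum_a2\lambda_a/\bar\lambda=32K$. Chebyshev's inequality gives the first claim.

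If $|\lambda-c_i|\le\Delta/2$, then $\alpha_i(\lambda)\ge1-n^{-10}$ by \eqref{eq:tail}, and so $|t_i(\lambda)-\lambda|\le n^{-4}$ by Cauchy--Schwarz. The second claim follows.
\end{IEEEproof}

\subsection{Arbitrary Estimators}\label{sec:arbitrary}

Take $K=d$ with $2\le d\le k$, subject to \eqref{eq:size}, and let $m\ge n$. Note that $\sum_ic_i=N$. Draw $p=(p_1,\dots,p_d)$ from the Dirichlet prior with parameters $mc_i/N$, and then draw $m$ samples from $p$. We record two properties of this experiment.

First, $p$ is aligned, with $i(a)=a$, with probability $1-o(1)$. Indeed, represent $p_i$ as a ratio of gamma variables. Chernoff's method bounds its tail beyond $x$ by $\exp(-m\,\mathrm{kl}(c_i/N,x))$, where $\mathrm{kl}$ is the binary relative entropy. Since $\mathrm{kl}(y,x)\ge(x-y)^2/(2\max\{x,y\})$, the variable $mp_i$ obeys \eqref{eq:tail} with $\mu=mc_i/N$. A union bound finishes the argument.

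Second, the posterior law of $p_i$ is a beta law whose parameters sum to $2m$ and are at least $m/(2d)$ and $m/4$. It is log-concave, with variance at least $1/(96dm)$. A log-concave density on the line is bounded by the reciprocal of its standard deviation \cite{lv}, so this density is at most $10\sqrt{dm}$. Hence any statistic $t$ satisfies
\begin{equation}\label{eq:needle}
\Pb(|t-\lambda_i|\le\rho\mid\text{data})\le\frac1{20},\qquad
\text{where }\ \rho=\frac N{400\sqrt{dm}}\ \text{ and }\ \frac{\rho^2}{\Delta^2}\ge\frac n{Cm\log n}.
\end{equation}
Here the data include any randomness of the estimator. Markov's inequality turns \eqref{eq:needle} into the following statement.
\begin{itemize}
\item[$(*)$] Suppose that we compute from the data finitely many guesses, each aimed at a specified $\lambda_i$, and nonnegative weights for them. With probability at least $9/10$, guesses that miss by more than $\rho$ carry at least half of the total weight.
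\end{itemize}

\begin{IEEEproof}[Proof of the lower bounds in Theorem \ref{thm:main}]
Let $d=\min\{k,\lfloor(n/(10^6\log n))^{1/3}\rfloor\}$, so that $d\ge d_*/(C\log^{1/3}n)$. We may assume $d\ge102^2$, since otherwise $m\ge n$ already gives the bounds.

Suppose that $\hat p$ is $n$-universal for additive problems, and let $\hat\lambda_a=N\hat p(a)$. For aligned $p$ with $i(a)=a$, choose $\xi=(\lambda_1,\dots,\lambda_d)$. This choice is allowed because it depends on $p$ but not on the sample. By Lemma \ref{lem:family} and a union bound, with probability at least $1/3$ given $p$,
\begin{equation}\label{eq:both}
F_0(\hat p)\ge d-51\sqrt d\ge d/2\qquad\text{and}\qquad F_\xi(\hat p)\le51\sqrt d .
\end{equation}
Now regard $t_i(\hat\lambda_a)$ as a guess of $\lambda_i$ with weight $\alpha_i(\hat\lambda_a)^2$. By $(*)$, with probability at least $9/10$,
\begin{equation}\label{eq:miss}
F_\xi(\hat p)\ge\frac{\rho^2}{2\Delta^2}F_0(\hat p).
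\end{equation}
So \eqref{eq:both} and \eqref{eq:miss} hold together with positive probability. This forces $\sqrt d\,\rho^2/\Delta^2\le204$, and therefore $m\ge n\sqrt d/(C\log n)$.

Suppose next that $\hat p$ is simultaneously $n$-universal for additive problems. Maximizing over $\sigma$ shows that $\sum_i|T_i(\hat p)-T_i(p)|\le50\sqrt d$ with probability at least $2/3$. By Lemma \ref{lem:family}, with probability at least $2/3-o(1)$,
\[
\sum_i|c_i+\Delta T_i(\hat p)-\lambda_i|\le51\Delta\sqrt d .
\]
By $(*)$ with equal weights, the left side is at least $d\rho/2$ with probability at least $9/10$. This forces $d\rho^2/\Delta^2\le102^2$, and therefore $m\ge nd/(C\log n)$.
\end{IEEEproof}

\subsection{Profile Maximum Likelihood}

With $m$ samples one can resolve about $m^{1/3}$ distinct probabilities. We show that on such a source PML reproduces the empirical distribution, and so inherits its bias.

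\begin{IEEEproof}[Proof of Theorem \ref{thm:pml}]
Let $q=\lfloor\sqrt{m/n}\rfloor$, $d=\lfloor(n/(10^6q\log n))^{1/3}\rfloor$ and $K=dq$. Then \eqref{eq:size} holds, and $(m/\log n)^{1/3}/C\le K\le m^{1/3}\le k$. Let $p$ have the $K$ rates
\[
c_i+(2l-q-1)\frac\Delta{4q},\qquad 1\le i\le d,\quad 1\le l\le q .
\]
They sum to $N$, lie within $\Delta/4$ of their centers, and are at least $\Delta/(2q)$ apart.

Let $W_a$ be the observed counts, and put $u=m\Delta/(8qN)$. For every $\mu\le3m/(2K)$, the right side of \eqref{eq:tail} is at most $n^{-10}$. So with probability $1-o(1)$ all counts are within $u$ of their means. Then the $K$ nonzero counts lie in $[m/(2K),3m/(2K)]$ and are at least $2u$ away from each other and from $0$. We work on this event in Part (a).

\emph{Part (a) --} Let $\hat p$ be a PML estimate, and pad the counts with zeros to length $k$. Then $\hat p$ maximizes $\sum_\pi\prod_a\hat p(a)^{W_{\pi(a)}}$, where $\pi$ ranges over the permutations of the alphabet. Draw $\pi$ with probability proportional to its term in this sum, and set $Y_a=W_{\pi(a)}$ and $\mu_a=m\hat p(a)$. Multiplying $\hat p(a)$ by $e^t$ and renormalizing cannot increase the sum. That is,
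\[
\E e^{tY_a}\le\big(1+\hat p(a)(e^t-1)\big)^m\le\exp(\mu_a(e^t-1))\qquad\text{for all real }t.
\]
Comparing derivatives at $t=0$ gives $\mu_a=\E Y_a\le3m/(2K)$ and $\E Y_a^2\le\mu_a+\mu_a^2$. Also, \eqref{eq:tail} gives $\Pb(|Y_a-\mu_a|\ge u)\le n^{-10}$. By the separation of the counts, $Y_a$ takes a single value with probability at least $1-n^{-10}$, and $\mu_a$ is within $mn^{-10}$ of that value.

If this value is $0$, then $\mu_a<1$ and $2\mu_a\le\E Y_a^2\le\mu_a+\mu_a^2$, so $\mu_a=0$. A nonzero count cannot be this value for two different symbols, since $\pi$ assigns it to only one. As $\sum_a\mu_a=m$, every nonzero count is used. After relabeling, $\hat p$ therefore has exactly $K$ atoms, and $|\hat p(a)-W_a/m|\le n^{-10}$. In particular, $\hat p$ is aligned.

\emph{Part (b) --} Take $\xi=(c_1,\dots,c_d)$ and $e_a=NW_a/m-\lambda_a$. By Part (a) and Lemma \ref{lem:family}, with probability $1-o(1)$,
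\[
F_\xi(\hat p)-F_\xi(p)=\frac2{\Delta^2}\sum_a(\lambda_a-c_{i(a)})e_a+\frac1{\Delta^2}\sum_ae_a^2+o(1).
\]
The first term has mean zero and variance at most $N^2/(m\Delta^2)=o(K)$. The second is at least $\bar\lambda N/(2m\Delta^2)$ times Pearson's statistic $\sum_a(W_a-mp(a))^2/(mp(a))$. This statistic has mean $K-1$ and variance at most $2K+m^{-1}\sum_a1/p(a)\le4K$, so it exceeds $K/2$ with probability $1-o(1)$. Hence, with probability $1-o(1)$,
\[
\frac{F_\xi(\hat p)-F_\xi(p)}{\sqrt K}\ \ge\ \frac{n\sqrt K}{Cm\log n}-1\ \ge\ \frac{n}{Cm^{5/6}\log^{7/6}n}-1\ \ge\ \frac{\sqrt{\log n}}C-1 .
\]
Since $(F_\xi,25\sqrt K)$ is $n$-solvable, the theorem follows.
\end{IEEEproof}

\section{Applications}\label{sec:applications}

\subsection{Rare-Events Sources and Other Models}

Some problems are solvable only under a promise on the source. Definitions \ref{def:solvable} and \ref{def:universal} make sense with $\cP_k$ replaced by any nonempty class $\mathcal Q\subseteq\cP_\infty$ that is closed under relabeling.

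\begin{corollary}\label{cor:models}
If $D_n(p)\le D$ for all $p\in\mathcal Q$, then there is a $\mathcal Q$-valued estimator that is simultaneously $n$-universal on $\mathcal Q$ and uses $O(nD\log^4n)$ samples.
\end{corollary}
\begin{IEEEproof}
Take $\hat p$ from Theorem \ref{thm:upper}(ii) with $k=\infty$ and $\eta=1/10$. Choose $\hat q\in\mathcal Q$ to minimize $\TV(\Pi_n(\hat q),\Pi_n(\hat p))$ to within $1/10$. With probability at least $2/3$ we have $\TV(\Pi_n(\hat p),\Pi_n(p))\le3/10$, and then $\TV(\Pi_n(\hat q),\Pi_n(p))\le7/10$. The proof of Lemma \ref{lem:reduction}(ii) applies unchanged on $\mathcal Q$.
\end{IEEEproof}

Thus $O(n^{4/3}\log^4n)$ samples suffice for every model. For the sources of \cite{wvk,otd}, where $\check c/n\le p(a)\le\hat c/n$, we have $D\le1+\sqrt{\hat c}$. In that regime the universality sought by OTD extends to all solvable symmetric problems, with their own accuracies up to a factor of two, at a polylogarithmic cost in samples.

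\subsection{Lipschitz Problems}

Han \cite[Theorem 1]{han} proved the following bound for $k$ polynomially smaller than $n^{1/3}$, assuming that the sorted $\ell_1$ risk of $\hat p$ is at most $n^{o(1)}\sqrt{k/n}$. He conjectured that the assumption can be dropped. Inequality \eqref{eq:needle} confirms this.

\begin{corollary}
Let $2\le k\le(n/\log n)^{1/3}/100$. Every $n$-sample estimator $\hat p$ with values in $\cP_k$ satisfies
\[
\sup_{f\ 1\text{-Lipschitz}}\ \sup_{p\in\cP_k}\ \E_p\Big|\sum_{a=1}^kf(\hat p(a))-\sum_{a=1}^kf(p(a))\Big|\ \ge\ \frac1C\sqrt{\frac kn}.
\]
\end{corollary}
\begin{IEEEproof}
Use the prior of Section \ref{sec:arbitrary} with $d=k$ and $m=n$. Given $p$, take $f(x)=\min_i|x-p_i|$, so that the second sum vanishes. Regard $N\hat p(a)$ as a guess of the $\lambda_i$ whose center $c_i$ is nearest to it. Since $\rho<\Delta/2$, no other rate is within $\rho$ of this guess when $p$ is aligned with $i(a)=a$. By \eqref{eq:needle}, each $a$ has $f(\hat p(a))>\rho/N$ with probability at least $19/20-o(1)$. The error averaged over the prior is thus at least $k\rho/(2N)=\sqrt{k/n}/800$.
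\end{IEEEproof}

\subsection{Algorithmic Considerations and Open Questions}

Our results concern the number of samples. The fit in each heavy group involves only $O(\log n)$ power sums, but it is not a convex program, and we make no claim that it runs in polynomial time. We have not tried to optimize the logarithmic factors in Theorem \ref{thm:main}, and we do not know whether the overhead in Corollary \ref{cor:models} can be made constant for rare-events sources. The exact exponent of PML also remains open: Theorem \ref{thm:pml} shows only that it is at least $6/5$.

\end{document}
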